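\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[]{Dip and ramp for the kicked Sherrington--Kirkpatrick model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The linear ramp in the spectral form factor is the usual signature of many body quantum chaos. For spins of fixed dimension, its known proofs need dual unitarity, or a circuit so deep that one period imitates Haar measure. We prove it for $n$ qubits with Gaussian Ising couplings of variance $J^2/n$, kicked periodically by a generic transverse field $h$. For $3\le t\le\exp(c\min(J,\log n))$ the form factor is shown to be $4t(1+\cos^t2h)^n$ up to explicit errors, in agreement with the random phase approximation of Kos, Ljubotina and Prosen, and its joint moments are also found. This determines the Thouless time and the dip, and gives the ramp of the circular orthogonal ensemble with exponentially distributed fluctuations. A coupling $J$ of order $\log\log n$ is enough. For a chain of such systems, with interactions of polylogarithmic range, we obtain in addition the domain wall factor predicted by Chan, De Luca and Chalker.
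\end{abstract}

\maketitle

\section{Introduction}
\subsection{Aim of the paper}\label{S1.1}
For a random $N\times N$ unitary matrix $W$, the graph of the average of $|\Tr W^t|^2$ against $t$ is a standard test of quantum chaos. One expects a model dependent decay, a dip, a linear ramp, and a plateau at $t$ of order $N$. The semiclassical explanation of the ramp is due to Berry \cite{Be85}, and much of the present interest comes from the Sachdev--Ye--Kitaev model and black holes \cite{C+17,SSS18}. Forrester, Kieburg, Li and Zhang \cite{FKLZ22} computed the whole curve for Dyson Brownian motion on $U(N)$ started at the identity. Cipolloni, Erd\H{o}s and Schr\"oder \cite{CES23} obtained its early part for Wigner matrices. These ensembles have of order $N^2$ random parameters. The systems which motivate them are made of $n$ spins with few body interactions, so that $N=2^n$ and there are only a power of $\log N$ parameters.

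Much less is known about such systems. Bertini, Kos and Prosen \cite{BKP18,BKP21} proved the ramp for dual unitary circuits in the thermodynamic limit, and Ippoliti \cite{Ip26} has embedded it in a static Hamiltonian. The ramp also holds when one period is an approximate unitary design, as can be arranged at low depth \cite{SHH25}. In these examples there is no initial decay whose length grows with the system.

For generic systems this length, the Thouless time, is expected to diverge, and two mechanisms have been proposed. Chan, De Luca and Chalker \cite{CDC18a,CDC18b} took the local dimension to infinity and found domain walls between different pairings of Feynman histories; see \cite{GC21,Ch26} for developments. Kos, Ljubotina and Prosen \cite{KLP18} treated kicked Ising spins by assuming that all $2^n$ interaction phases are independent, and found a decay due to the relaxation of single spins. They listed the justification of this random phase approximation for physical interactions as an open problem. The approximation has been used since, for example in \cite{RP20}. For mean field models there are also non-rigorous saddle point derivations of the ramp \cite{SSS18,W+22}.

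Our aim is to prove the ramp, together with both mechanisms, for qubits with random two body interactions. As far as we know this is the first proof of the ramp for an interacting system of fixed local dimension whose Thouless time diverges.

\subsection{The model and its statistical quantities}\label{S1.2}
Let $\sigma^x_j,\sigma^z_j$ be Pauli matrices on $(\mathbb C^2)^{\otimes n}$, and let $\{g_{ij}\}$ be independent standard Gaussians. The kicked Sherrington--Kirkpatrick model has the Floquet operator
\begin{equation}\label{W}
W=\exp\Big(-ih\sum_{j=1}^n\sigma_j^x\Big)e^{-iH},\qquad H={J\over\sqrt n}\sum_{i<j}g_{ij}\sigma_i^z\sigma_j^z .
\end{equation}
With $\langle\cdot\rangle$ the average over the couplings, its spectral form factor is $K_n(t)=\langle|\Tr W^t|^2\rangle$. We fix $h$ throughout, and require
\[
\chi:=\cos2h,\qquad 0<|\chi|<1 .
\]
(For $|\chi|=1$ the kick flips all the spins or none, and for $\chi=0$ there is an extra symmetry.) The operator $W$ commutes with $\prod_j\sigma_j^x$, and is conjugate to a symmetric matrix. Random matrix theory therefore predicts two independent blocks from the circular orthogonal ensemble, giving the ramp $K_n(t)\sim2\cdot2t$ for $1\ll t\ll2^n$.

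To introduce space, take $\ell$ blocks of $n$ qubits, with independent copies $H_1,\dots,H_\ell$ of $H$ and further independent standard Gaussians $g^b_{ij}$. Set
\begin{equation}\label{Wl}
W_\ell=\exp\Big(-ih\sum_{b,j}\sigma_{b,j}^x\Big)\exp\Big(-i\sum_{b=1}^\ell H_b-i{J'\over n}\sum_{b=1}^{\ell-1}\sum_{i,j=1}^ng^b_{ij}\sigma^z_{b,i}\sigma^z_{b+1,j}\Big).
\end{equation}
This is a chain of $\ell n$ qubits with interactions of range $2n$.

Given integers $t_1,\dots,t_k\ge3$, let $\cT$ be a disjoint union of cycles of these lengths. Write $T=\sum_it_i$, and let $\tau^+$ be the successor of $\tau\in\cT$. Denote by $\cD$ the group of $T\times T$ signed permutation matrices which preserve
\[
q(u)=\sum_{\tau\in\cT}u_\tau u_{\tau^+},\qquad u\in\{\pm1\}^\cT .
\]
An element of $\cD$ is an automorphism of the graph $\cT$ combined with one sign for each cycle. Thus if $k_t$ of the $t_i$ are equal to $t$, then
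\begin{equation}\label{D}
|\cD|=\prod_tk_t!\,(4t)^{k_t}.
\end{equation}

\subsection{Heuristics of the dip and the ramp}\label{S1.3}
In the $\sigma^z$ basis, $\Tr W^t$ is a sum over closed histories $u_1,\dots,u_n\in\{\pm1\}^t$ of the spins. The kicks give the history $u$ a real amplitude $a(u)$. In $|\Tr W^t|^2$ there is a second set of histories $u_1',\dots,u_n'$, and the average over the couplings penalises any difference between $u_i\cdot u_j$ and $u_i'\cdot u_j'$.

Suppose first that $J=\infty$ and $n\gg t$. Equality of all the scalar products typically forces $u_j'=Du_j$, with one signed permutation $D$ for all $j$. The contribution of $D$ is $(\sum_ua(u)a(Du))^n$. By the Cauchy--Schwarz inequality this is largest for the $4t$ elements of $\cD$, where it equals $(1+\chi^t)^n$. Hence one predicts
\begin{equation}\label{pred}
K_n(t)\approx4t(1+\chi^t)^n .
\end{equation}
This is the formula of \cite{KLP18}, with a factor of two for the conserved parity. The ramp emerges at the Thouless time
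\[
t_{\rm Th}={\log n\over|\log|\chi||}.
\]

At finite $J$, a disagreement between $u'_j$ and $Du_j$ at one time costs only a factor $e^{-2J^2}$, and there are $nt$ places at which it can occur. These terms have both signs. For $J\ll\sqrt{\log n}$ the sum of their absolute values is much larger than any power of $n$, so (\ref{pred}) can only be true through cancellation. The cancellation has a physical source. When the histories are nearly paired, each spin sees the others as a noisy field. It then evolves by a channel which fixes the identity, whatever the time correlations of the noise may be.

The proof follows this outline. Absolute values are used only to show that the histories are nearly paired, and the nearly paired sum is then evaluated with its signs.

\subsection{Plan of the paper and main results}
Section \ref{S2} gives an exact sum over histories. In Section \ref{S3} the sum is reduced to neighbourhoods of the pairings $D\in\cD$. Section \ref{S4} treats a single spin in a self-consistent noisy field. In Section \ref{S5} these are combined to prove the following.

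\begin{theorem}\label{T1}
There are constants $c_*,J_0>0$, depending only on $h$, with the following property. Let $J_*:=\min(J,\log n)\ge J_0$, and let $t_1,\dots,t_k\ge3$ have sum $T\le e^{c_*J_*}$ and minimum $t_{\min}$. Then
\begin{multline}\label{main}
\log\Big\langle\prod_{i=1}^k|\Tr W^{t_i}|^2\Big\rangle=\log|\cD|+n\sum_{i=1}^k\log(1+\chi^{t_i})\\
+{\rm O}\big(e^{-c_*J^2}n|\chi|^{t_{\min}}\big)+{\rm O}\big(e^{-2c_*J_*}\big),
\end{multline}
where $|\cD|$ is given by (\ref{D}), and the implied constants depend only on $h$.
\end{theorem}

The case $k=1$ is (\ref{pred}). The theorem applies with $J$ fixed and $n\to\infty$, which is the usual scaling of the spin glass. It also applies with couplings of order one, that is $J\asymp\sqrt n$, and then covers $t\le n^{c_*}$. To reach past the Thouless time it is enough that $J$ grow like $\log\log n$.

\begin{coro}\label{C1}
Let $n\to\infty$ with $J\ge2c_*^{-1}\log\log n$, and consider times $3\le t\le e^{c_*J_*}$ which may depend on $n$.
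\begin{enumerate}
\item[(i)] $K_n(t)\sim4t$ if and only if $t-t_{\rm Th}\to\infty$. If $t-t_{\rm Th}$ is bounded, then $K_n(t)\sim4t\,e^{n\chi^t}$.
\item[(ii)] For $\chi>0$, the minimum of $K_n$ over this range of times is attained at $t=(\log n+\log\log n)/|\log\chi|+{\rm O}(1)$.
\item[(iii)] Let $k$ be fixed, and let $t_1,\dots,t_k$ be distinct, with $t_i-t_{\rm Th}\to\infty$ and $t_i={\rm o}(e^{c_*J_*})$. Then the variables $|\Tr W^{t_i}|^2/4t_i$ converge in law to independent exponentials of mean one.
\end{enumerate}
\end{coro}

Part (iii) is a many body counterpart of the theorem of Diaconis and Shahshahani \cite{DS94}. It shows that the form factor is not self-averaging, as argued in general by Prange \cite{Pr97}.

For the chain (\ref{Wl}), different blocks can choose different pairings. Take $k=1$, and let $G_0$ be the $t\times t$ matrix with entries $(\chi^s+\chi^{t-s})/(1+\chi^t)$, where $s=|\tau-\tau'|$.

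\begin{theorem}\label{T2}
Let $n$ be large depending on $h$. Suppose $2\le\ell\le\exp(n^{1/3})$, $J\ge\log(\ell n)$, $J'\ge0$ and $3\le t\le n^{c_*}$. Then for some $\vartheta$ with $|\vartheta|\le3n^{-1/5}$,
\begin{equation}\label{chain}
\langle|\Tr W_\ell^t|^2\rangle=4t(1+\chi^t)^{\ell n}\Big(\sum_{D\in\cD}e^{-(1+\vartheta)J'^2\Tr G_0^2(1-D)}\Big)^{\ell-1}\Big(1+{\rm O}\Big({1\over n}\Big)\Big).
\end{equation}
\end{theorem}

The sum over $\cD$ is the partition function of one domain wall. A range $n=(\log\ell)^{2/c_*}$ is enough for (\ref{chain}) to extend beyond the Thouless time; see Remark \ref{R5}.

\begin{remark} $ $\\
1.~The plateau is not reached. Times beyond a small power of $n$ remain open, as do times beyond $e^{c_*J}$ when $J$ is fixed. \\
2.~For Dyson Brownian motion on $U(N)$, once the spectrum covers the circle, the dip is at a power of order $\log N$ \cite{FKLZ22}. Here the initial decay is doubly exponential, and the dip is at order $\log\log N$.
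\end{remark}

\section{The sum over histories}\label{S2}
Below, $c$ and $C$ denote positive constants which depend only on $h$ and may change between occurrences. The hypotheses of Theorem \ref{T1} are in force, and $J_0$, and with it $n$, is taken as large as required. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm.

\subsection{An exact formula}
Let $v=e^{-ih\sigma^x}$. For $u\in\{\pm1\}^\cT$ with $s$ changes of sign along $\cT$, put
\[
a(u)=\prod_{\tau\in\cT}v_{u_{\tau^+},u_\tau}=(\cos h)^{T-s}(-i\sin h)^s .
\]
This is real since $s$ is even, and it depends only on $q(u)=T-2s$. The matrix $(|v_{\pm\pm}|^2)$ has eigenvalues $1$ and $\chi$, so
\[
Z:=\sum_ua(u)^2=\prod_{i=1}^k(1+\chi^{t_i}).
\]
Introduce the probability measure $\mu$ and the signed weight $w$ by
\[
\mu(u)={a(u)^2\over Z}\propto|\cot h|^{q(u)},\qquad w(u,u')={a(u)a(u')\over Z}.
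\]
Note that $|\cot h|\ne1$ and $|w(u,u')|=\sqrt{\mu(u)\mu(u')}$. A history of all the spins is a matrix $X\in\{\pm1\}^{\cT\times n}$ with columns $u_1,\dots,u_n$.

\begin{proposition}\label{P2.1}
With $\Phi(X,X')={J^2\over4n}\|X^\top X-X'^\top X'\|_F^2$ we have
\begin{equation}\label{sum}
\Big\langle\prod_{i=1}^k|\Tr W^{t_i}|^2\Big\rangle=Z^n\sum_{X,X'}e^{-\Phi(X,X')}\prod_{j=1}^nw(u_j,u_j').
\end{equation}
\end{proposition}

\begin{proof}
Expanding in the $\sigma^z$ basis gives
\[
\prod_{i=1}^k\Tr W^{t_i}=\sum_X\exp\Big(-{iJ\over\sqrt n}\sum_{i<j}g_{ij}\,u_i\cdot u_j\Big)\prod_ja(u_j).
\]
Multiply by the complex conjugate and average over $\{g_{ij}\}$. The result is (\ref{sum}), because $X^\top X-X'^\top X'$ is symmetric with zero diagonal.
\end{proof}

\subsection{The single spin measure}
The measure $\mu$ is an Ising model on $\cT$, and flipping one coordinate changes $\mu(u)$ by a bounded factor. For $\tau\ne\tau'$, a $(\tau,\tau')$-square will mean a set of four histories which agree outside $\{\tau,\tau'\}$. Then
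\begin{equation}\label{sq}
\mu(B)\ge c\quad\text{whenever $B$ meets every $(\tau,\tau')$-square, for some $\tau\ne\tau'$.}
\end{equation}

We require a small ball estimate, and for this the geometric Brascamp--Lieb inequality \cite{Ba89} in the following form. Let $e_\tau$ be unit vectors in a Euclidean space, and let $p_\tau>0$ satisfy $\sum_\tau p_\tau e_\tau e_\tau^\top=1$. If $g$ is a standard Gaussian vector and $\gamma$ a standard Gaussian scalar, then for $f_\tau\ge0$,
\begin{equation}\label{BL}
\E\prod_\tau f_\tau(g\cdot e_\tau)^{p_\tau}\le\prod_\tau\big(\E f_\tau(\gamma)\big)^{p_\tau}.
\end{equation}

\begin{proposition}\label{P2.2}
There is $c_0\in(0,1]$, depending only on $h$, such that $\E_\mu e^{-|\Pi u|^2}\le e^{-c_0r}$ for every orthogonal projection $\Pi$ on $\mathbb R^\cT$ of rank $r$. In particular $G_0:=\E_\mu uu^\top\ge c_0$.
\end{proposition}

\begin{proof}
Put $p_\tau=\Pi_{\tau\tau}$. Colour $\cT$ with three colours so that neighbours differ, and choose a colour class $I$ with $\sum_{\tau\in I}p_\tau\ge r/3$. Given the other coordinates, those in $I$ are independent and take each value with probability at least $c$. Their characteristic functions therefore have modulus at most $e^{-c\sin^2y}$. With $g$ a standard Gaussian vector in the range of $\Pi$,
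\[
\E_\mu e^{-|\Pi u|^2}=\E_g\E_\mu e^{i\sqrt2g\cdot u}\le\E_g\prod_{\tau\in I}e^{-c\sin^2(\sqrt2g_\tau)} .
\]
Discard the indices with $p_\tau=0$, and let $e_\tau$ be the normalised $\tau$-th column of $\Pi$, so that $g_\tau=\sqrt{p_\tau}\,g\cdot e_\tau$. Apply (\ref{BL}) with $f_\tau(y)=\exp(-c\,p_\tau^{-1}\sin^2(\sqrt{2p_\tau}y))$ for $\tau\in I$, and $f_\tau=1$ otherwise. For ${1\over2}\le|y|\le1$ we have $\sin^2(\sqrt{2p_\tau}y)\ge2p_\tau/\pi^2$. Hence $\E f_\tau(\gamma)\le e^{-c}$ for $\tau\in I$, which gives the first claim. The second follows from the case $r=1$ and Jensen's inequality.
\end{proof}

For $k=1$ the transfer matrix shows that $G_0$ is the matrix in Theorem \ref{T2}.

\subsection{Generic histories}
We now fix
\[
c_*=10^{-4}c_0,\qquad\delta=e^{-c_0J_*/100},\qquad\kappa=c_0/4 .
\]
Thus $\delta$ is small, and
\begin{equation}\label{par}
T\le\delta^{-1/100},\qquad J_*\le\delta^{-1/100},\qquad\delta\ge n^{-1/100}.
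\end{equation}
Any set of $T\times T$ matrices of norm at most one has an $\eta$-net for $\|\cdot\|$ of size at most $(3/\eta)^{T^2}$, for $\eta\le1$. With $\eta=1/(n^2T)$ this is at most $e^{\sqrt n}$, and all nets below have this mesh. Also $|\cD|\le e^{\sqrt n}$.

Let $r(X)$ be the number of eigenvalues of $Q=XX^\top/n$ which are less than $\kappa$. Call $X$ \emph{generic} if $r(X)=0$ and if, for each $D\in\cD\setminus\{1\}$, more than $2\delta n$ columns satisfy $Du_j\ne u_j$.

\begin{proposition}\label{P2.3}
Let the columns of $X$ be independent with law $\mu$. Then
\[
\E\big[e^{c_0nr(X)/4}\,;\,X\text{ not generic}\big]\le e^{-cn}.
\]
\end{proposition}

\begin{proof}
If $r(X)\ge r\ge1$, then some $\Pi$ in a net of the rank $r$ projections satisfies $\sum_j|\Pi u_j|^2\le nr\kappa+1$. By Markov's inequality and Proposition \ref{P2.2}, this has probability at most $e^{\sqrt n}e^{nr\kappa+1}e^{-c_0nr}\le e^{-c_0nr/2}$. Summing over $r$ deals with the case $r(X)\ge1$.

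For $D\ne1$, either some coordinate is sent to its negative, or $(Du)_\tau=\pm u_{\tau'}$ for some $\tau\ne\tau'$. In both cases (\ref{sq}) gives $\mu\{Du\ne u\}\ge c$. Hoeffding's inequality and a union bound over $\cD$ complete the proof.
\end{proof}

\section{Pairing structure}\label{S3}
We make repeated use of the Schur test: a non-negative kernel whose row and column sums are at most $s$ has norm at most $s$ on $\ell^2$. Set $\lambda={1\over4}\sqrt{c_0/2}\,J_*$, so that $1\le\lambda\le\log n$ and $e^{-\lambda}\le\delta^4$.

\subsection{Alignment of two histories}
The first step is a variant of the Procrustes inequalities used in low rank matrix recovery \cite{Tu16}. It allows for small singular values.

\begin{proposition}\label{P3.1}
For all $X,X'$ there is a $T\times T$ orthogonal matrix $O$ such that
\[
\Phi(X,X')\ge\lambda\|X'-OX\|_F^2-{c_0\over8}n\big(r(X)+r(X')\big).
\]
\end{proposition}

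\begin{proof}
Let $P=X^\top X/n$ and $P'=X'^\top X'/n$. The maximum over $O$ of $\Tr(X'^\top OX)/n$ is the trace norm of $XX'^\top/n$. By polar decomposition this is the trace norm of $\sqrt P\sqrt{P'}$, and so is at least $\Tr\sqrt P\sqrt{P'}$. Denote the eigenvalues and orthonormal eigenvectors of $P$ by $\alpha_i,\psi_i$, and those of $P'$ by $\alpha'_j,\psi'_j$. For the best $O$,
\[
{1\over n}\|X'-OX\|_F^2\le\|\sqrt P-\sqrt{P'}\|_F^2=\sum_{i,j}\Big(\sqrt{\alpha_i}-\sqrt{\smash[b]{\alpha_j'}}\Big)^2(\psi_i\cdot\psi_j')^2 .
\]
Put $\kappa'=\sqrt{c_0/2}/J_*\le\kappa$. The squared difference is at most $(\alpha_i-\alpha'_j)^2/\kappa'$ if one of $\alpha_i,\alpha_j'$ is at least $\kappa'$. Otherwise we bound it by $\alpha_i+\alpha_j'$. Since $P$ and $Q$ have the same nonzero eigenvalues, the sum is at most
\[
\|P-P'\|_F^2/\kappa'+\kappa'\big(r(X)+r(X')\big).
\]
It remains to multiply by $J_*^2n\kappa'/4=\lambda n$ and to use $\Phi\ge{1\over4}J_*^2n\|P-P'\|_F^2$.
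\end{proof}

\subsection{Orthogonal matrices which nearly preserve the cube}
For orthogonal $O$ define
\[
k_O(u,u')=e^{-\lambda|u'-Ou|^2},\qquad z(O)=\sum_{u,u'}|w(u,u')|\,k_O(u,u').
\]
Summing over each coordinate of $u'$ shows
\begin{equation}\label{row}
\sum_{u'}k_O(u,u')\le\prod_\tau\Big(e^{-\lambda(1-|(Ou)_\tau|)^2}+e^{-\lambda}\Big)\le1+\delta^3 .
\end{equation}
The column sums obey the same bound, since $|u'-Ou|=|O^\top u'-u|$. The first half of the next proof is a crude form of the Friedgut--Kalai--Naor theorem \cite{FKN02}.

\begin{proposition}\label{P3.2}
For each orthogonal $O$, either $z(O)\le1-cT^{-5}$, or there is $D\in\cD$ such that the terms of $z(O)$ with $u'=Du$ sum to at most $1$, and the others sum to at most $\delta^3$.
\end{proposition}

\begin{proof}
Put $\eta=1/(4T^2)$. Suppose first that $|O_{\rho\tau}O_{\rho\tau'}|\ge\eta$ for some $\rho$ and some $\tau\ne\tau'$. Let $y=(Ou)_\rho$. The sum of $u_\tau u_{\tau'}(y^2-1)$ over a $(\tau,\tau')$-square is $8O_{\rho\tau}O_{\rho\tau'}$. So at some corner $|y^2-1|\ge2\eta$, and there $||y|-1|\ge\eta/\sqrt T$ because $|y|\le\sqrt T$. By (\ref{sq}) and (\ref{row}), the row sum of $k_O$ is at most $1-cT^{-5}$ on a set of $\mu$-measure at least $c$. The Cauchy--Schwarz inequality gives
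\[
z(O)^2\le\Big(\sum_{u,u'}\mu(u)k_O(u,u')\Big)\Big(\sum_{u,u'}\mu(u')k_O(u,u')\Big)\le(1+\delta^3-cT^{-5})(1+\delta^3).
\]
By (\ref{par}) the first alternative holds.

Now suppose that all such products are less than $\eta$. Each row of $O$ has an entry of modulus at least $T^{-1/2}$, so its other entries are at most $\eta\sqrt T$. The row is thus within $2\eta T$ of a signed coordinate vector. These vectors form a matrix $D$ with $\|O-D\|\le1/(2\sqrt T)$. Being invertible, $D$ is a signed permutation. If $u'$ and $Du$ differ in $s\ge1$ places, then $|u'-Ou|\ge2\sqrt s-{1\over2}\ge\sqrt s$. By the Schur test the terms with $u'\ne Du$ sum to at most $(1+e^{-\lambda})^T-1\le\delta^3$. The remaining terms sum to at most
\[
\sum_u\sqrt{\mu(u)\mu(Du)}=1-{1\over2}\sum_u\big(\sqrt{\mu(Du)}-\sqrt{\mu(u)}\big)^2\le1 .
\]
For $D\in\cD$ this is the second alternative. For $D\notin\cD$, the polynomial $q(Du)-q(u)$ contains some monomial $u_\tau u_{\tau'}$ with a nonzero integer coefficient. It therefore has modulus at least one at a corner of every $(\tau,\tau')$-square. At that corner $(\sqrt{\mu(Du)}-\sqrt{\mu(u)})^2\ge c\mu(u)$, so (\ref{sq}) gives $z(O)\le1-c$.
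\end{proof}

\subsection{Reduction to a single pairing}
For $D\in\cD$ let $\Omega_D$ be the set of pairs $(X,X')$ with $u_j'=Du_j$ for all but at most $\delta n$ values of $j$. Let $\mathcal B$ consist of the pairs for which $X$ is not generic, together with the pairs which lie in no $\Omega_D$. By the \emph{absolute weight} of a set of pairs we mean the sum over that set of $e^{-\Phi}\prod_j|w(u_j,u_j')|$.

\begin{proposition}\label{P3.3}
The absolute weight of $\mathcal B$ is at most $e^{-2\delta n}$. Consequently
\begin{equation}\label{red}
\Big\langle\prod_{i=1}^k|\Tr W^{t_i}|^2\Big\rangle=|\cD|Z^n\big(\cZ+{\rm O}(e^{-2\delta n})\big),\qquad\cZ:=\sum_{\Omega_1}e^{-\Phi}\prod_jw(u_j,u_j').
\end{equation}
\end{proposition}

\begin{proof}
Replacing $O$ by a nearest point of a net changes $\lambda\|X'-OX\|_F^2$ by at most $2\lambda/n\le1$. So by Proposition \ref{P3.1},
\[
e^{-\Phi}\prod_j|w(u_j,u'_j)|\le3\sum_{O\in\text{net}}f(X)f(X')\prod_jk_O(u_j,u_j'),\qquad f(X)=e^{c_0nr(X)/8}\prod_j\sqrt{\mu(u_j)} .
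\]
Fix $O$. By Proposition \ref{P2.3}, $f$ has $\ell^2$ norm at most $2$, and its restriction to the non-generic histories has norm at most $e^{-cn}$. The product kernel has norm at most $(1+\delta^3)^n$. Hence the pairs for which $X$ or $X'$ is not generic contribute at most $e^{-cn}$.

The other pairs in $\mathcal B$ have $r(X)=r(X')=0$, and lie in no $\Omega_D$. In the first case of Proposition \ref{P3.2} they contribute at most $z(O)^n\le e^{-3\delta n}$. In the second case they contribute at most
\begin{equation}\label{bin}
\sum_{s>\delta n}\binom ns\delta^{3s}\le\delta^{\delta n}(1+\delta^2)^n\le e^{-3\delta n}.
\end{equation}
The net has at most $e^{\sqrt n}$ points and $\delta n\ge n^{0.99}$, so the first claim follows.

A pair outside $\mathcal B$ lies in exactly one $\Omega_D$, by the definition of generic. The substitution $X'\mapsto DX'$ preserves $\Phi$ and $w$, so every $\Omega_D$ contributes the same amount to (\ref{sum}). This gives (\ref{red}).
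\end{proof}

\section{The dephased spin}\label{S4}
\subsection{Sum and difference variables}
To study $\cZ$ we use the variables of the Keldysh formalism, $m=(u+u')/2$ and $d=(u-u')/2$. Their entries lie in $\{0,\pm1\}$, and $|d|^2$ counts the disagreements. Set
\[
M={1\over n}\sum_jm_jm_j^\top,\qquad S={1\over n}\sum_jd_jd_j^\top,\qquad R={1\over n}\sum_jm_jd_j^\top .
\]
Since $u_i\cdot u_j-u_i'\cdot u_j'=2(m_i\cdot d_j+d_i\cdot m_j)$, we have
\begin{equation}\label{Phi}
\Phi=2J^2n\big(\Tr MS+\Tr R^2\big).
\end{equation}
For very large $J$ the disagreements can simply be discarded.

\begin{proposition}\label{P4.1}
Let $J\ge\log n$. The pairs in $\Omega_1$ with $X$ generic and $X'\ne X$ have absolute weight at most $2nTe^{-\kappa J^2}$. In particular $\cZ=1+{\rm O}(1/n)$.
\end{proposition}

\begin{proof}
At most $\delta n$ of the $d_j$ are nonzero. Hence $M\ge Q-\delta T\ge\kappa-\delta T$, and by the Cauchy--Schwarz inequality $|\Tr R^2|\le\|R\|_F^2\le\delta T\Tr S$. Thus $\Phi\ge\kappa J^2\sum_j|d_j|^2$, and the Schur test bounds the absolute weight by $(1+e^{-\kappa J^2})^{nT}-1$. The pairs with $X'=X$ contribute exactly $1$ to $\cZ$, and all the remaining pairs lie in $\mathcal B$.
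\end{proof}

\subsection{Cancellation of the disagreements}
For the rest of this section assume $J<\log n$, so that $J_*=J$. Put
\[
\eps=e^{-c_0J^2},\qquad x=|\chi|^{t_{\min}}.
\]
By (\ref{par}), any fixed power of $JT/\delta$ is much smaller than $\eps^{-1/100}$. For real symmetric $T\times T$ matrices $G$ and $\Delta$, define
\[
[F]_{G,\Delta}=\sum_{u,u'}F(u,u')\,w(u,u')\,e^{-2J^2(d^\top Gd+m^\top\Delta m)} .
\]
If $G\ge c_0/2$, the Schur test gives
\begin{equation}\label{off}
\sum_{u\ne u'}|w(u,u')|e^{-2J^2d^\top Gd}\le(1+\eps)^T-1\le2T\eps .
\end{equation}
This bound is not sufficient, as the single spin sum is to be raised to the power $n$. Unitarity improves it by the factor $x$.

\begin{proposition}\label{P4.2}
If $G\ge c_0/2$, then for all $\tau,\tau'\in\cT$,
\[
[1]_{G,0}=1+{\rm O}(T\sqrt\eps\,x),\qquad[d_\tau d_{\tau'}]_{G,0}={\rm O}(\sqrt\eps\,x).
\]
\end{proposition}

\begin{proof}
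Let $b\in\mathbb R^\cT$ be a centred Gaussian vector with covariance $J^2(G-c_0/2)$. Then $e^{-2J^2d^\top Gd}=\eps^{|d|^2}\E e^{-2ib\cdot d}$, and it suffices to prove the bounds uniformly in $b$.

For fixed $b$ the sum factorises over the cycles. A cycle of length $t$ contributes $(1+\chi^t)^{-1}$ times the trace of a product of $t$ linear maps on $2\times2$ matrices. The map at time $\tau$ multiplies the off diagonal entries by $\eps$, and then conjugates by $ve^{-ib_\tau\sigma^z}$. It fixes the identity and preserves the traceless matrices. On the latter, in the Pauli basis, it is $\mathcal R_\tau\Lambda$. Here $\Lambda={\rm diag}(\eps,\eps,1)$, and $\mathcal R_\tau$ is a rotation whose $zz$ entry is $\chi$. With $E_z$ the projection onto $\sigma^z$,
\[
\mathcal A_\tau:=\Lambda^{1/2}\mathcal R_\tau\Lambda^{1/2}\quad\text{satisfies}\quad\|\mathcal A_\tau-\chi E_z\|\le3\sqrt\eps .
\]
The trace is therefore
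\[
1+\Tr\prod_\tau\mathcal A_\tau=1+\chi^t+{\rm O}\big((|\chi|+3\sqrt\eps)^t-|\chi|^t\big)=1+\chi^t+{\rm O}(t\sqrt\eps|\chi|^t).
\]
As $1+\chi^t\ge1-|\chi|$, taking the product over the cycles proves the first estimate.

A factor $d_\tau$ inserts the map which annihilates diagonal matrices and multiplies the two off diagonal entries by $\pm1$. This map has norm one and commutes with $\Lambda$. It removes the contribution of the identity to its cycle, and it replaces $\mathcal A_\tau$ by a matrix of norm at most $3\sqrt\eps$. That cycle then contributes ${\rm O}(\sqrt\eps|\chi|^t)$. The product over the other cycles is bounded, and the second estimate follows.
\end{proof}

\subsection{The self-consistent field}
The conditions in the next proposition are the saddle point equations of the mean field theory. They are analogous to the equations used in \cite{SSS18}.

\begin{proposition}\label{P4.3}
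There are $G,\Delta$ such that the signed measure $\nu(F)=[F]_{G,\Delta}/[1]_{G,\Delta}$ satisfies
\begin{equation}\label{sc}
\nu(mm^\top)=G,\qquad\nu(dd^\top)=\Delta,\qquad\nu(md^\top)=0 .
\end{equation}
The measure $\nu$ is positive on $\{d=0\}$, and has total variation at most $\delta^3$ on $\{d\ne0\}$. Moreover $|G_{\tau\tau'}|\le2$, $\|\Delta\|_F\le\delta^3$, and
\begin{equation}\label{Gam}
\Gamma:=\log[1]_{G,\Delta}+2J^2\Tr G\Delta={\rm O}(\eps^{1/3}x).
\end{equation}
\end{proposition}

\begin{proof}
Write $|\cdot|_\infty$ for the largest modulus of an entry. Consider the compact convex set of symmetric pairs with $|G-G_0|_\infty\le\eps^{1/4}$ and $|\Delta|_\infty\le\eps^{1/2}$. On this set $G\ge c_0/2$ by Proposition \ref{P2.2}, and
\begin{equation}\label{del}
e^{-2J^2m^\top\Delta m}=1+{\rm O}(J^2T^2|\Delta|_\infty).
\end{equation}
By (\ref{off}), $\nu$ has total variation at most $3T\eps$ on $\{d\ne0\}$. On $\{d=0\}$ it equals $\mu\,(1+{\rm O}(J^2T^2\eps^{1/2}))$. Hence $(G,\Delta)\mapsto(\nu(mm^\top),\nu(dd^\top))$ maps the set continuously into itself, and Brouwer's theorem gives a fixed point. The third equation in (\ref{sc}) holds because $\nu$ is invariant under $u\leftrightarrow u'$.

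Only (\ref{Gam}) remains. At the fixed point, (\ref{off}) and (\ref{del}) give
\[
|\Delta|_\infty\le2\,\big|[dd^\top]_{G,0}\big|_\infty+CJ^2T^3\eps|\Delta|_\infty ,
\]
so $|\Delta|_\infty={\rm O}(\sqrt\eps\,x)$ by Proposition \ref{P4.2}. Also $[1]_{G,\Delta}=[1]_{G,0}+{\rm O}(J^2T^2|\Delta|_\infty)$. A second use of Proposition \ref{P4.2} shows $\Gamma={\rm O}(J^2T^2\sqrt\eps\,x)$.
\end{proof}

\section{The spectral form factor}\label{S5}
\subsection{Evaluation of $\cZ$}

\begin{proposition}\label{P5.1}
For $J<\log n$ we have $\cZ=e^{n\Gamma}(1+{\rm O}(\delta^{1/3}))$.
\end{proposition}

\begin{proof}
With $G,\Delta$ as in Proposition \ref{P4.3}, define vectors in $\mathbb R^{2T^2}$ by
\[
A(u,u')=2J^2(mm^\top-G,\ md^\top),\qquad B(u,u')=(dd^\top-\Delta,\ dm^\top).
\]
They satisfy $\nu(A)=\nu(B)=0$ and $|A|,|B|\le L:=\delta^{-1/25}$, while $|B|\le\delta^3$ on $\{d=0\}$. Let $\bar A,\bar B$ be their averages over the $n$ spins. In (\ref{Phi}) substitute
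\[
\Tr MS=\Tr(M-G)(S-\Delta)+\Tr GS+\Tr M\Delta-\Tr G\Delta .
\]
This gives
\[
\cZ=e^{n\Gamma}\sum_{\Omega_1}e^{-n\bar A\cdot\bar B}\prod_j\nu(u_j,u_j').
\]

Let $\xi\in\mathbb C^{2T^2}$ have density proportional to $e^{-n|\xi|^2}$, and put $\alpha=\delta^{1/4}$. With the dot product bilinear,
\[
e^{-n\bar A\cdot\bar B}=\E_\xi\prod_je^{Y(u_j,u_j')},\qquad Y=\alpha\,\xi\cdot A-\alpha^{-1}\,\bar\xi\cdot B .
\]
The unequal scaling is possible because $B$ is rarely of order one. It follows that
\begin{equation}\label{xi}
e^{-n\Gamma}\cZ=\E_\xi\sum_{s\le\delta n}\binom ns\varphi_0^{n-s}\varphi_1^s,\qquad\varphi_0=\nu(e^Y;d=0),\quad\varphi_1=\nu(e^Y;d\ne0).
\end{equation}
On $\{d=0\}$ the measure $\nu$ is positive with mass $1+{\rm O}(\delta^3)$, and $\nu(A;d=0)={\rm O}(\delta^3L)$. Put $\theta=\delta^{2/5}$, which is much larger than $\alpha^2L^2=\delta^{0.42}$. Using Hoeffding's lemma for $\varphi_0$, we obtain for all $\xi$
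\begin{equation}\label{phi}
|\varphi_0|\le e^{\delta^2+\theta|\xi|^2},\qquad|\varphi_1|\le\delta^3e^{2L|\xi|/\alpha}.
\end{equation}
We divide (\ref{xi}) at $|\xi|=\rho:=\alpha/L=\delta^{0.29}$, and note that $\E_\xi e^{yn|\xi|^2}=(1-y)^{-2T^2}$ for $y<1$.

Suppose $|\xi|>\rho$. By (\ref{phi}) the sum in (\ref{xi}) has modulus at most
\[
\exp\big(n(\delta^2+\theta|\xi|^2+2\delta L|\xi|/\alpha+\delta^3)\big)\le e^{n|\xi|^2/4},
\]
since $\delta L/\alpha=\delta^{0.71}$ is much smaller than $\rho$. The contribution of this region, and also its probability, is therefore at most $2^{2T^2}e^{-n\rho^2/4}\le\delta$.

Suppose $|\xi|\le\rho$, so that $|Y|\le2$. Adding the terms with $s>\delta n$ changes the sum by at most $e^{-\delta n}e^{n\theta|\xi|^2}$, by (\ref{phi}) and the method of (\ref{bin}). This has expectation at most $\delta$. The completed sum is $\nu(e^Y)^n$. Since $\nu(Y)=0$,
\[
\nu(e^Y)=1+{\rm O}\big((\alpha^2L^2+\delta^3L^2/\alpha^2)|\xi|^2\big)=1+{\rm O}(\theta|\xi|^2).
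\]
Thus $|\nu(e^Y)^n-1|\le e^{C\theta n|\xi|^2}-1$, which has expectation ${\rm O}(\theta T^2)={\rm O}(\delta^{1/3})$.
\end{proof}

\subsection{The dip and the ramp --- proof of Theorem \ref{T1} and Corollary \ref{C1}}
For $J\ge\log n$, substitute Proposition \ref{P4.1} in (\ref{red}). For $J<\log n$, substitute Proposition \ref{P5.1}. In the latter case $|\Gamma|\le\delta$ by (\ref{Gam}), so the error in (\ref{red}) is negligible compared with $e^{n\Gamma}$. Since $\eps^{1/3}\le e^{-c_*J^2}$ and $\delta^{1/3}\le e^{-2c_*J_*}$, in both cases we obtain (\ref{main}).

Under the assumption of the corollary $e^{c_*J_*}\ge(\log n)^2$, and the theorem gives
\[
\log{K_n(t)\over4t}=(1+{\rm o}(1))\,n\log(1+\chi^t)+{\rm O}\big((\log n)^{-4}\big)
\]
uniformly in $t$. As $n|\chi|^t=|\chi|^{t-t_{\rm Th}}$, this proves (i).

For (ii), let $t_0$ be the integer part of $(\log n+\log\log n)/|\log\chi|$, and write $t=t_0+s$. Then $n\log(1+\chi^t)\asymp\chi^s/\log n$, so
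\[
\log{K_n(t)\over K_n(t_0)}\ge\log\Big(1+{s\over t_0}\Big)+{c\chi^s-C\over\log n}.
\]
The right hand side is positive once $|s|$ exceeds a constant.

For (iii), apply the theorem with $t_i$ repeated $p_i$ times. By (\ref{D}) the corresponding joint moment converges to $\prod_ip_i!$, and these moments determine the limit law. \hfill$\square$

\subsection{Domain walls --- proof of Theorem \ref{T2}}
Here $k=1$, $T=t$ and $J_*=\log n$. As in Proposition \ref{P2.1}, $Z^{-\ell n}\langle|\Tr W_\ell^t|^2\rangle$ is a sum over pairs $(X_b,X_b')$, $b=1,\dots,\ell$. The summand is the product of the weights in (\ref{sum}) for the blocks and of the link factors $e^{-\Psi_b}$, where
\[
\Psi_b={J'^2\over2n^2}\|X_b^\top X_{b+1}-X_b'^\top X_{b+1}'\|_F^2\ge0 .
\]

Call $X$ \emph{typical} if it is generic and $(1-n^{-1/5})G_0\le Q\le(1+n^{-1/5})G_0$. By Proposition \ref{P2.3}, and Hoeffding's inequality for the entries of $Q$, the typical histories have $\mu^{\otimes n}$-measure $p\ge1-\exp(-n^{2/5})$. Call a block \emph{good} if $X_b$ is typical and $X_b'=D_bX_b$ for some $D_b\in\cD$. This $D_b$ is then unique, and the weight of the block is $\mu^{\otimes n}(X_b)>0$. By Propositions \ref{P3.3} and \ref{P4.1}, the pairs which are not good have absolute weight at most
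\[
e^{-2\delta n}+4t\cdot2nte^{-\kappa J^2}+4t\exp(-n^{2/5})\le\beta:={1\over\ell n^2}.
\]

For two adjacent good blocks put $D=D_b^\top D_{b+1}$ and $Q_b=X_bX_b^\top/n$. Then
\[
\Psi_b={J'^2\over2}\Tr\big(Q_b(1-D)Q_{b+1}(1-D)^\top\big).
\]
This is monotone in each of $Q_b$ and $Q_{b+1}$, and $G_0$ commutes with $D$. Hence the ratio of $\Psi_b$ to $J'^2\Tr G_0^2(1-D)$ is within $3n^{-1/5}$ of one, unless both vanish. Let $y_b=y(X_b,X_{b+1})$ be the sum of $e^{-\Psi_b}$ over $D\in\cD$. The term $D=1$ shows that $y_b\ge1$. The terms in which all the blocks are good sum to
\[
\mathcal G=4t\;\E\Big[\prod_{b=1}^{\ell-1}y_b\,;\ X_1,\dots,X_\ell\text{ typical}\Big],
\]
where the $X_b$ are independent with law $\mu^{\otimes n}$. By the bounds on $\Psi_b$ and the intermediate value theorem, $\mathcal G$ is $4t\,p^\ell$ times the $(\ell-1)$-th power of the sum in (\ref{chain}), for some admissible $\vartheta$. Also $p^\ell=1+{\rm O}(1/n)$.

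Now fix a set of $s\ge1$ blocks, and consider the terms in which exactly these are not good. Take absolute values, and replace by one the link factors which touch them. The $s$ blocks then contribute at most $\beta^s$. The good blocks form at most $s+1$ segments. Each segment gives a factor $4t$, together with the $y_b$ of its links. Since every $y_b\ge1$, the total is at most $(4t\beta/p)^s\mathcal G$. Summing over all the sets gives at most $((1+4t\beta/p)^\ell-1)\mathcal G={\rm O}(\mathcal G/n)$. \hfill$\square$

\begin{remark}\label{R5} $ $\\
1.~The lightest domain wall can be found explicitly. As $t\to\infty$, the entries of $G_0^2$ at cyclic distance $s$ converge uniformly to $\chi^s(s+(1+\chi^2)/(1-\chi^2))$, whose modulus decreases in $s$. For a signed reflection $D$ one has $\Tr G_0^2D={\rm O}(1)$. It follows that
\[
\min_{D\in\cD\setminus\{1\}}\Tr G_0^2(1-D)=t\Big({1-|\chi|\over1+|\chi|}+{\rm o}(1)\Big),
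\]
the minimum coming from a shift by one time step with the sign of $\chi$. \\
2.~Fix $J'>0$, and let $\ell\to\infty$ with $n=\lceil(\log\ell)^{2/c_*}\rceil$ and $J\ge\log(\ell n)$. By Theorem \ref{T2} and the previous remark, for each fixed $\eta>0$ the form factor of the chain is $4t(1+{\rm o}(1))$ when
\[
(1+\eta)\max\Big({1\over|\log|\chi||},\ {1+|\chi|\over(1-|\chi|)J'^2}\Big)\log\ell\le t\le n^{c_*}.
\]
Below the first threshold the factor $(1+\chi^t)^{\ell n}$ moves away from one, and below the second the domain wall factor diverges. These are the mechanisms of \cite{KLP18} and \cite{CDC18b} respectively, and the strength of the link decides which of them sets the Thouless time.
\end{remark}

\end{document}
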